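\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\varepsilon}
\newcommand{\n}{\nabla}
\newcommand{\cA}{{\cal A}}
\newcommand{\cB}{{\cal B}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cV}{{\cal V}}
\newcommand{\tO}{\widetilde O}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{remark}[Theorem]{Remark}
\newenvironment{Remark}{\begin{remark}\rm}{\end{remark}}

\title{Existence of asymmetric capillary--gravity\\ waves on deep water}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

We study waves of permanent form on an infinitely deep, irrotational perfect fluid, under gravity and surface tension. In suitable units both physical constants equal $1$. A wave with profile $\eta$ and velocity potential $\phi$, moving with speed $c$ in the direction $x_1$, is then a solution of
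\begin{equation}\tag{WW}
\left\{
\begin{array}{ll}
\Delta\phi=0 & \text{for } y<\eta(x),\\[2pt]
\n\phi\to0 & \text{as } y\to-\infty,\\[2pt]
\phi_y-\n\eta\cdot\n_x\phi=-c\,\eta_{x_1} & \text{on } y=\eta(x),\\[2pt]
-c\,\phi_{x_1}+\frac12|\n\phi|^2+\eta-{\rm div}\dfrac{\n\eta}{\sqrt{1+|\n\eta|^2}}=0 & \text{on } y=\eta(x).
\end{array}
\right.
\end{equation}
Here $x\in\R^d$, with $d=1$ for two-dimensional flows and $d=2$ for three-dimensional ones. The wave is {\it solitary} if $\eta\not\equiv0$ and $\eta(x)\to0$ as $|x|\to\infty$. The problem is invariant under the reflection of each horizontal coordinate, and an old question asks whether its periodic and solitary solutions must inherit these symmetries. We refer to \cite{OS,Sur} for surveys.

For gravity waves, symmetry has been proved under hypotheses on the shape or on the speed, see e.g. \cite{Ga,CSt}. On the other hand, starting with Zufiria \cite{Zu}, asymmetric waves have been found numerically. For (WW), periodic ones are computed in \cite{SS,GWV}, two-dimensional solitary ones in \cite{WVM}, and three-dimensional solitary ones in \cite{WV}.

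One group of rigorous results concerns water of finite depth and $d=1$. There a centre manifold reduction leads to a Hamiltonian ODE, which has many multi-pulse orbits \cite{BGT,BG}. This reduction to an ODE is not available in infinite depth. Asymmetric periodic solutions have also been obtained, by bifurcation from a double eigenvalue, for a model equation of Whitham type \cite{MS}. In infinite depth the study of this kind of bifurcation has led to nonexistence statements \cite{Se}.

A second group of papers treats (WW) itself, for $c$ slightly below the least speed $\sqrt2$ of linear waves. Iooss and Kirrmann \cite{IK} for $d=1$, and Buffoni, Groves and Wahl\'en \cite{BGW} for $d=2$, construct solitary waves that are, to leading order, wave packets whose envelope solves the cubic Schr\"odinger equation. To our knowledge, the existence of asymmetric periodic or solitary solutions of (WW) has not been proved.

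We show that such waves exist, with arbitrarily small amplitude. More precisely:

\begin{description}
\item[$(i)$] Let $d=1$. For every sufficiently large $\Lambda$ there are waves of minimal period $\Lambda$ with no vertical axis of symmetry. Their number, at a suitable fixed speed, tends to infinity with $\Lambda$. See Theorem \ref{th:per} and Corollary \ref{cor:per}.

\item[$(ii)$] Let $d=2$. For every $c<\sqrt2$ close to $\sqrt2$ there is a fully localized solitary wave whose profile is invariant under no isometry of the plane other than the identity. See Theorem \ref{th:3d}.

\item[$(iii)$] Let $d=1$. For every $n$ there are solitary waves made of $n$ separate packets. See Corollary \ref{cor:chain}.
\end{description}

These solutions are superpositions of packets of amplitude $O(\e)$, where $c^2=2-\e^2$. Two packets interact through the overlap of their envelopes, which is exponentially small in their distance and depends on their phases. In deep water they also interact through the mean flow that each induces \cite{Dy,ADG}. This second effect is of higher order in $\e$, but it decays only algebraically. The two forces balance at a distance of about $\log(1/\e)$ envelope widths, and some of the resulting equilibria are not symmetric.

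The phase of a whole group of packets is not determined by our expansions, so the equilibria form tori. To find true critical points near such a torus we estimate the gradient of a reduced functional and apply a theorem of Conley and Zehnder \cite{CZ}, a technique used for Schr\"odinger equations by Ambrosetti, Malchiodi and Secchi \cite{AMS}. The splitting of frequencies in Section \ref{sec:env} follows \cite{BGW}, but we need the next term of the expansion. Balances between exponential and slowly varying forces are familiar for Schr\"odinger equations with potentials, see \cite{KW,WY}.

The reduction occupies Sections \ref{sec:prel}--\ref{sec:fdr}. The equilibria are found in Section \ref{sec:bal}, and the existence theorems are stated and proved in Section \ref{sec:main}.

\

{\bf Notation}
\begin{itemize}
\item Throughout, $c^2=2-\e^2$ and $L=\log(1/\e)$, with $\e>0$ small.
\item $\Omega$ is $\R^d$ or, for $d=1$, the circle $\R/\Lambda\Z$ with $\e\Lambda\ge1$. Constants never depend on $\e$ or $\Lambda$.
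\item $\tO(\e^a)$ is a quantity bounded by $C\e^aL^C$, and $o(1)$ refers to $\e\to0$.
\item $D=-i\n_x$, and $f(x)=\int\hat f(k)e^{ik\cdot x}dk$, the integral being a sum on the circle. Thus $\|f\|^2_{L^2}=c_\Omega\|\hat f\|_{L^2}^2$, with $c_\Omega=(2\pi)^d$ or $\Lambda$. The {\it spectrum} of $f$ is the support of $\hat f$. Symbols with $|k|$ in the denominator are set equal to $0$ at $k=0$.
\item When $d=1$, second components of horizontal vectors are omitted.
\end{itemize}

\section{Preliminaries}\label{sec:prel}

Given $\eta$, let $\psi$ be the harmonic function of finite Dirichlet energy in $\{y<\eta\}$ such that $\psi_y-\n\eta\cdot\n_x\psi=\eta_{x_1}$ on the surface. With $\phi=-c\psi$, problem (WW) becomes
$$
\cG(\eta):=\eta-{\rm div}\frac{\n\eta}{\sqrt{1+|\n\eta|^2}}+c^2\Big(\psi_{x_1}+\frac12|\n\psi|^2\Big)\Big|_{y=\eta}=0 .
$$
It is classical (see \cite{BGW}) that $\cG$ is the $L^2$ gradient of
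$$
J(\eta)=\int_\Omega\Big(\frac12\eta^2+\sqrt{1+|\n\eta|^2}-1\Big)-c^2T(\eta),\qquad T(\eta)=\frac12\int_{y<\eta}|\n\psi|^2 .
$$
The linear part of $\cG$ is $m(D)$, where
\begin{equation}\label{eq:m}
m(k)=1+|k|^2-c^2\frac{k_1^2}{|k|}=(|k|-1)^2+\frac{2k_2^2}{|k|}+\e^2\frac{k_1^2}{|k|}.
\end{equation}

We use norms adapted to wave packets. For a function $F(k)\ge0$ put
$$
[F]=\|F\|_{L^1}+\e^{d/2}c_\Omega^{1/2}\|F\|_{L^2}.
$$
Young's inequality gives $[F_1*F_2]\le[F_1][F_2]$. Hence the space $\cA^j$ of complex functions with norm $\|f\|_{\cA^j}=[(1+|k|)^j|\hat f|]$ is a Banach algebra, contained in $C^j\cap H^j$.

\begin{Lemma}\label{lem:an}
There are $\rho_0,C>0$ such that $\cG$ and $J$ extend holomorphically to the ball $\|\eta\|_{\cA^2}<\rho_0$, where
$$
\|\cG(\eta)-m(D)\eta\|_{\cA^0}\le C\|\eta\|_{\cA^2}^2,\qquad \e^d|J(\eta)|\le C .
$$
The $l$-linear Taylor coefficient of $\cG$ maps functions with compact spectra $S_1,\dots,S_l$ to a function with spectrum in $S_1+\dots+S_l$. A real zero of $\cG$ in this ball gives a classical solution of {\rm(WW)}.
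\end{Lemma}
\begin{pf}
Let $\tilde\eta=e^{z|D|}\eta$, $z\le0$, and flatten the domain by $y=z+\tilde\eta(x,z)$. The Dirichlet form acquires the coefficient matrix $I+Q$, where $Q$ is an analytic function of $\n\tilde\eta$ vanishing at $0$. Set
\begin{equation}\label{eq:f}
f=|D|^{-1}\eta_{x_1},\qquad {\bf v}_0=\n e^{z|D|}f .
\end{equation}
The gradient ${\bf v}$ of $\psi(x,z+\tilde\eta)$ is characterized by
\begin{equation}\label{eq:v}
{\bf v}+{\cal P}(Q{\bf v})={\bf v}_0,
\end{equation}
where $\cal P$ is the orthogonal projection of $L^2(\Omega\times\R_-)^{d+1}$ onto gradients. Moreover $T=\frac12\int{\bf v}_0\cdot{\bf v}$.

Let $\cB$ be the Banach algebra of functions $b(x,z)$ such that $\hat b(k,\cdot)$ is continuous and tends to $0$ at $-\infty$, with norm $[\sup_z|\hat b(k,z)|]$. Then $\n\tilde\eta$ and ${\bf v}_0$ are bounded in $\cB$ by $C\|\eta\|_{\cA^1}$. For $k\neq0$ the Neumann Green function of $|k|^2-\partial_z^2$ is $(e^{-|k||z-z'|}+e^{|k|(z+z')})/(2|k|)$. So, at frequency $k$, the operator $\cal P$ is the projection on the vertical component plus an integral operator with kernel bounded by $C|k|e^{-|k||z-z'|}$. At $k=0$ only the first part is present. Therefore $\cal P$ is bounded on $\cB^{d+1}$ by an absolute constant.

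For $\rho_0$ small, (\ref{eq:v}) is thus solved by a Neumann series which converges both in $\cB$ and in $L^2$. The trace at $z=0$ maps $\cB$ into $\cA^0$, and on the surface $\n\psi$ is obtained from $\bf v$ by a matrix analytic in $\n\tilde\eta$. The curvature term is the divergence of a power series in $\n\eta\in\cA^1$. This proves the bound for $\cG$. The bound for $J$ follows from $|J(\eta)|\le C\|\eta\|^2_{H^1}$. The identity $dJ=\cG$ extends from smooth real $\eta$ by density and analyticity.

All Taylor coefficients are built from products and from operators acting frequency by frequency, whence the statement on spectra. Finally, $\eta\in C^2$, and $\bf v$ is continuous up to $z=0$ and tends uniformly to $0$ as $z\to-\infty$. So a zero of $\cG$ is a classical solution.
\end{pf}

We shall need the first Taylor terms, for real $\eta$ with compact spectrum away from $0$. One has $T=\frac12\int\eta_{x_1}G(\eta)^{-1}\eta_{x_1}$, where $G(\eta)=|D|+G_1+G_2+\dots$ is the Dirichlet--Neumann operator. According to \cite{CS},
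$$
G_1=D\cdot\eta D-|D|\eta|D|,\qquad G_2=|D|\eta|D|\eta|D|-\tfrac12\big(|D|^2\eta^2|D|+|D|\eta^2|D|^2\big).
$$
With $f$ as in (\ref{eq:f}), put
$$
g=G_1f=-{\rm div}(\eta\n f)-|D|(\eta\eta_{x_1}).
$$
The cubic and quartic terms of $T$ are $-\frac12\int fg$ and $\frac12\int g|D|^{-1}g-\frac12\int fG_2f$. Hence the quadratic term of $\cG$ and the quartic term of $J$ are
\begin{align}
\cG_2&=\tfrac12c^2\big(|\n f|^2-\eta_{x_1}^2\big)-c^2\partial_{x_1}|D|^{-1}g,\label{eq:G2}\\
J_4&=-\frac18\int|\n\eta|^4+\frac{c^2}2\int\Big(\eta^2\eta_{x_1}\Delta f+\eta\eta_{x_1}|D|(\eta\eta_{x_1})-g|D|^{-1}g\Big).\label{eq:J4}
\end{align}

Let $U$ be the positive radial solution of $-\Delta U+U=2U^3$ in $H^1(\R^d)$. We recall the following facts, see \cite{GNN,Kw,We}. The function $U$ and its derivatives are $O(e^{-|X|})$. As $r\to\infty$, $r^{(d-1)/2}e^rU(r)$ has a positive limit and $U'/U\to-1$. The linearization at $U$ of the complex equation $-\Delta A+A=2|A|^2A$ has kernel spanned over $\R$ by $iU$ and the functions $\partial_{X_l}U$.

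\section{The envelope functional}\label{sec:env}

Let $0<\delta\le1/10$, to be fixed in Section \ref{sec:fdr}, and let $S$ be the union of the closed balls of radius $\delta$ about $\pm e_1$. We write $\eta=\eta_1+\eta_2$ with $\eta_1=1_S(D)\eta$.

\begin{Lemma}\label{lem:h}
On a ball of $1_S(D)\cA^2$, of radius depending only on $\delta$, there is a holomorphic map $\eta_2=h(\eta_1)$ with $\|h(\eta_1)\|_{\cA^2}\le C\|\eta_1\|_{\cA^2}^2$ and the following properties. Real critical points of $J(\eta_1+h(\eta_1))$ give solutions of {\rm(WW)}, and
\begin{equation}\label{eq:Jred}
J(\eta_1+h(\eta_1))=\frac12\int\eta_1\,m(D)\eta_1+{\cal Q}(\eta_1)+O\big(\e^{-d}\|\eta_1\|_{\cA^2}^6\big),
\end{equation}
where ${\cal Q}=J_4-\frac12\int\cG_2\,m(D)^{-1}\cG_2$.
\end{Lemma}
\begin{pf}
By (\ref{eq:m}), $m(k)\ge C^{-1}(1+|k|)^2$ outside $S$. By Lemma \ref{lem:an} and the contraction principle, the equation $(1-1_S(D))\cG(\eta_1+\eta_2)=0$ has a unique small solution $h(\eta_1)$. It is holomorphic, and real for real $\eta_1$. The gradient of $J(\eta_1+h(\eta_1))$ is then $1_S(D)\cG=\cG$, which gives the first assertion.

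By induction, the term of degree $l$ in $h$ has spectrum in the $l$-fold sum $S+\dots+S$. The term of degree $l$ in $J(\eta_1+h(\eta_1))$ therefore vanishes unless this sum contains $0$. In particular it vanishes for $l=3,5$. Since $S+S$ does not meet $S$, the quadratic term of $h$ is $-m(D)^{-1}\cG_2$, and the term of degree four is $\cal Q$. The remainder is bounded by Cauchy's estimates, because $\e^dJ$ is bounded.
\end{pf}

Write a real $\eta_1$ as $u+\bar u$, where $u$ has spectrum in $\{e_1+\kappa:|\kappa|\le\delta\}$. Then
$$
{\cal Q}(\eta_1)=c_\Omega\int_{k^1+k^2=k^3+k^4}q\;\hat u(k^1)\,\hat u(k^2)\,\overline{\hat u(k^3)\,\hat u(k^4)},\qquad k^j=e_1+\kappa^j .
$$
The long range force comes from the part of the symbol $q$ which is not smooth.

\begin{Lemma}\label{lem:q}
Let $p=k^1-k^3$ and $\rho=\max_j|\kappa^j|$. One can take
$$
q=-\frac{11}4+\ell(\kappa^1,\dots,\kappa^4)-4\,\frac{p_1^2}{|p|}+O(\rho^2+\e^2),
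$$
where $\ell$ is a fixed linear form.
\end{Lemma}
\begin{pf}
Each of $g$, $\eta\eta_{x_1}$ and $\cG_2$ is the sum of a {\it high} part, with spectrum near $\pm2e_1$, and of a {\it low} part, bilinear in $(u,\bar u)$, with spectrum near $0$. The two parts are orthogonal.

The high parts, together with the two terms $|\n\eta|^4$ and $\eta^2\eta_{x_1}\Delta f$ of (\ref{eq:J4}), contribute a smooth function of the $\kappa^j$ and of $\e^2$. To find its value at the origin, take $\eta=2\cos x_1$, $f=-2\sin x_1$, $c^2=2$. Then
$$
\eta\eta_{x_1}=-2\sin2x_1,\qquad g=0,\qquad \cG_2=4\cos2x_1,\qquad m(2e_1)=1 .
$$
The mean values of $|\n\eta|^4$, $\eta^2\eta_{x_1}\Delta f$, $\eta\eta_{x_1}|D|(\eta\eta_{x_1})$ and $\cG_2^2$ are $6$, $-2$, $4$ and $8$. The value sought is $-\frac68-2+4-\frac82=-\frac{11}4$. The first order Taylor term is $\ell$.

As for the low parts, consider the coefficient of $\hat u(k^1)\overline{\hat u(k^3)}$. It equals $ip_1$ in $\eta\eta_{x_1}$, and $-2e_1+O(\rho)$ in $\eta\n f$. Hence it equals $2ip_1+O(|p|\rho)$ in $g$. In $|\n f|^2-\eta_{x_1}^2$ it is smooth and vanishes at $\rho=0$. So by (\ref{eq:G2}) it is $O(\rho)$ in $\cG_2$. Consequently the low parts of $\eta\eta_{x_1}$ and $\cG_2$ contribute $O(\rho^2)$ to $q$, while that of $g$ contributes $-2c^2p_1^2/|p|+O(\rho^2)$.
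\end{pf}

We now pass to the slow variables
$$
X=(\e x_1,\ \e x_2/\sqrt2),\qquad \kappa=(\e s_1,\ \e s_2/\sqrt2),
$$
where $s$ is dual to $X$. If $\Omega=\R^d$, let $\cH=H^1(\R^d;{\mathbb C})$. In the periodic case put $P=\e\Lambda$, and let $\cH$ consist of the $H^1_{loc}$ functions with $A(X+P)=e^{-i\Lambda}A(X)$, integrals being taken over one period. We regard $\cH$ as a real Hilbert space, with the $H^1$ norm $\|\cdot\|$ and scalar product $(\cdot|\cdot)$. Let $\Pi$ be the projection on the frequencies with $|\kappa|\le\delta$. To $A\in\cH$ we associate
$$
u=\e\gamma\,(\Pi A)(X)\,e^{ix_1},\qquad \gamma=2/\sqrt{11},\qquad \eta_1=u+\bar u,
$$
and we define
$$
I_\e(A)=\frac{J(\eta_1+h(\eta_1))}{2^{(d+1)/2}\gamma^2\e^{4-d}}+\frac12\|A-\Pi A\|^2,\qquad I_0(A)=\frac12\|A\|^2-\frac12\int|A|^4 .
$$
The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:L1}
\|\widehat{\Pi A}\|_{L^1}\le CL^{1/2}\|A\|,\qquad \|\eta_1\|_{\cA^2}\le C\e L^{1/2}\|A\| .
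\end{equation}
Thus, for $\e$ small, $I_\e$ is defined and smooth on any prescribed ball of $\cH$. Its critical points satisfy $A=\Pi A$ and give solutions of (WW).

\begin{Lemma}\label{lem:I}
$(a)$ On bounded sets of $\cH$,
$$
I_\e(A)=I_0(A)+\frac12\int\bar A\,M_\e(D_X)A+\tO(\e)\quad\text{in } C^2,
$$
where $M_\e$ is real and $|M_\e(s)|\le C_0\min\{\delta,\e|s|\}(1+|s|^2)$, with $C_0$ independent of $\delta$.

$(b)$ On bounded sets of $\cH\cap H^3$, with the $H^3$ norm,
$$
I_\e(A)=I_0(A)+\e I_{loc}(A)-\frac{8\e}{11}\int|A|^2\mu(D_X)|A|^2+\tO(\e^2)\quad\text{in } C^1 .
$$
Here $\mu(s)=s_1^2(s_1^2+s_2^2/2)^{-1/2}$. The functional $I_{loc}$ is the integral of a fixed polynomial in $A$, $\bar A$ and their derivatives, with terms of degree two and four, invariant under $A\mapsto e^{i\theta}A$.
\end{Lemma}
\begin{pf}
We examine the three terms of (\ref{eq:Jred}). By (\ref{eq:L1}) and Cauchy's estimates, the last one contributes $\tO(\e^2)$ in $C^2$.

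The quadratic part of $I_\e$ is $\frac12\|A\|^2+\frac12\int\bar AM_\e A$, where
$$
M_\e(s)=\e^{-2}m(e_1+\kappa)-1-|s|^2\quad\text{if }|\kappa|\le\delta,
$$
and $M_\e=0$ otherwise. By (\ref{eq:m}), $m(e_1+\kappa)=\kappa_1^2+2\kappa_2^2+\e^2+O(|\kappa|^3+\e^2|\kappa|)$. This gives the bound on $M_\e$. One more term of Taylor's formula gives $M_\e=\e M(s)+O(\e^2(1+|s|)^4)$ with a cubic polynomial $M$. This also holds, trivially, where $|\kappa|>\delta$.

In the quartic term, the error in Lemma \ref{lem:q} is $O(\e^2(1+\max|s^j|^2))$. The largest of the $|s^j|$ is at most three times the second largest. Estimating the corresponding two factors in $H^1$, and the other two by (\ref{eq:L1}), we see that this error defines a quadrilinear form of norm $\tO(\e^2)$ on $\cH$. The three main terms of $q$ give, with $B=\Pi A$,
$$
-\frac12\int|B|^4+\e\,(\text{local terms with one derivative})-\frac{8\e}{11}\int|B|^2\mu(D_X)|B|^2 .
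$$
In the same way, the last two are forms of norm $\tO(\e)$. It remains to replace $\Pi A$ by $A$. For $(a)$ we use $\|A-\Pi A\|_{L^2}\le C\e\|A\|$ and $H^1\subset L^6$. For $(b)$ we use $\|A-\Pi A\|\le C\e^2\|A\|_{H^3}$.
\end{pf}

\section{The finite dimensional reduction}\label{sec:fdr}

Fix $n\ge1$. Given centres $\xi_1,\dots,\xi_n\in\R^d$ and phases $\theta_1,\dots,\theta_n$, we set
$$
Z=\sum_je^{i\theta_j}U_j,\qquad U_j=U(\cdot-\xi_j).
$$
In the periodic case $j$ runs over $\Z$, with $\xi_{j+n}=\xi_j+P$ and $\theta_{j+n}=\theta_j-\Lambda$, so that $Z\in\cH$. In that case $\sum_{i<j}$ means the sum over $1\le i\le n$ and all $j>i$. We always assume
\begin{equation}\label{eq:sep}
|\xi_i-\xi_j|>L\qquad(i\ne j).
\end{equation}
Then, for $i\neq j$,
\begin{equation}\label{eq:UU}
\sup U_iU_j=O(\e),\qquad \int_{\R^d}U_iU_j=\tO(\e).
\end{equation}
The same bounds hold for derivatives, and after summation over $j\ne i$.

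Let $\partial_a$ be the derivative with respect to any of the $(d+1)n$ parameters $(\xi,\theta)$. Put $Z_a=\partial_aZ$, and let $T_Z$ be the span of the $Z_a$. Their Gram matrix tends to a positive diagonal matrix as $\e\to0$. Each $e^{i\theta_j}U_j$ solves $-\Delta A+A=2|A|^2A$, so (\ref{eq:UU}) yields
\begin{equation}\label{eq:app}
\|\n I_0(Z)\|=\tO(\e),\qquad \|I_0''(Z)Z_a\|=\|\partial_a\n I_0(Z)\|=\tO(\e).
\end{equation}

\subsection{Solving the equation on $T_Z^\perp$}

Let $\pi^\perp$ be the orthogonal projection onto $T_Z^\perp$.

\begin{Lemma}\label{lem:inv}
There is $c_*>0$, depending only on $n$ and $d$, such that for $\e$ small
$$
\|\pi^\perp I_0''(Z)w\|\ge c_*\|w\|\qquad\forall\,w\in T_Z^\perp .
$$
\end{Lemma}
\begin{pf}
Otherwise, along a sequence $\e\to0$, there are $w\in T_Z^\perp$ with $\|w\|=1$ and $\pi^\perp I_0''(Z)w\to0$. By (\ref{eq:app}), $I_0''(Z)w\to0$. Any weak local limit of $e^{-i\theta_j}w(\cdot+\xi_j)$ belongs to the kernel of the linearized equation at $U$ and is orthogonal to that kernel. Hence it is zero. It follows that $\int|Z|^2|w|^2\to0$, and so $(I_0''(Z)w|w)\to1$, a contradiction.
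\end{pf}

From now on $\delta$ is fixed so that $C_0\delta\le c_*/2$.

\begin{Lemma}\label{lem:w}
For $\e$ small there is a unique $w=w(\xi,\theta)\in T_Z^\perp$ with $\|w\|\le\e^{1/2}$ and $\n I_\e(Z+w)\in T_Z$. It is smooth in $(\xi,\theta)$, and $\|w\|=\tO(\e)$. The function $\Phi_\e(\xi,\theta)=I_\e(Z+w)$ satisfies
\begin{equation}\label{eq:dPhi}
\partial_a\Phi_\e=\partial_a[I_\e(Z)]+\tO(\e^2).
\end{equation}
Each critical point of $\Phi_\e$ gives a solution of {\rm(WW)} such that, uniformly in $x$,
\begin{equation}\label{eq:shape}
\eta(x)=\frac{4\e}{\sqrt{11}}\sum_jU(X-\xi_j)\cos(x_1+\theta_j)+\tO(\e^2).
\end{equation}
\end{Lemma}
\begin{pf}
The self-adjoint operator ${\cal L}=\pi^\perp I_0''(Z)$ on $T_Z^\perp$ has an inverse of norm at most $1/c_*$. By Lemma \ref{lem:I}$(a)$,
$$
\|I_\e''(Z+w)-I_0''(Z)\|\le c_*/2+o(1)\qquad\text{for }\|w\|\le\e^{1/2}.
$$
Since $Z$ is bounded in $H^2$, the same lemma and (\ref{eq:app}) give $\|\n I_\e(Z)\|=\tO(\e)$. Therefore $w\mapsto w-{\cal L}^{-1}\pi^\perp\n I_\e(Z+w)$ is a contraction of the ball of radius $\e^{1/2}$, with constant $2/3$. Its fixed point is $\tO(\e)$, and it is smooth by the implicit function theorem.

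Write $\n I_\e(Z+w)=\sum c_bZ_b$, so that $c_b=\tO(\e)$. Differentiating $(w|Z_b)=0$ we get $(\partial_aw|Z_b)=\tO(\e)$. Hence
\begin{equation}\label{eq:cb}
\partial_a\Phi_\e=\sum_bc_b\big[(Z_b|Z_a)+\tO(\e)\big]=(\n I_\e(Z+w)|Z_a)+\tO(\e^2).
\end{equation}
The $Z_a$ are bounded in $H^2$. So Lemma \ref{lem:I}$(a)$ and (\ref{eq:app}) imply $\|I_\e''(Z+tw)Z_a\|=\tO(\e)$ for $0\le t\le1$, and (\ref{eq:dPhi}) follows.

The matrix in square brackets in (\ref{eq:cb}) is invertible. Thus at a critical point of $\Phi_\e$ all the $c_b$ vanish, and $\eta=\eta_1+h(\eta_1)$ solves (WW). By (\ref{eq:L1}), $\|\Pi(Z+w)-Z\|_\infty=\tO(\e)$ and $\|h(\eta_1)\|_\infty=\tO(\e^2)$. This is (\ref{eq:shape}).
\end{pf}

\begin{Remark}\label{rem:tr}
Horizontal translations act on $\cH$ by the isometries $A\mapsto e^{-i\zeta_1/\e}A(\cdot-\zeta)$, $\zeta\in\R^d$, which preserve $I_\e$. By the uniqueness of $w$, the function $\Phi_\e$ is invariant under $(\xi_j,\theta_j)\mapsto(\xi_j+\zeta,\theta_j-\zeta_1/\e)$. So it is enough to find critical points of its restriction to $\{\xi_1=0\}$.
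\end{Remark}

\subsection{Expansion of the reduced functional}

Define
$$
V_0(X)=\frac1{X^2}\quad(d=1),\qquad\qquad V_0(X)=\frac{X_1^2-X_2^2}{(X_1^2+2X_2^2)^{5/2}}\quad(d=2).
$$
This function is even and homogeneous of degree $-d-1$.

\begin{Lemma}\label{lem:Phi}
Up to an error $\tO(\e^2)$, the gradient of $\Phi_\e$ coincides with that of
\begin{equation}\label{eq:model}
-\sum_{i<j}E(|\xi_i-\xi_j|)\cos(\theta_i-\theta_j)+\e\sum_{i<j}V(\xi_i-\xi_j).
\end{equation}
The functions $E$ and $V$ do not depend on $\e$, and there are $a_0,b_0>0$ such that, at infinity,
$$
E(r)\sim-E'(r)\sim a_0\,r^{-(d-1)/2}e^{-r},\qquad \n V(X)=b_0\n V_0(X)+O(|X|^{-d-3}).
$$
\end{Lemma}
\begin{pf}
We use (\ref{eq:dPhi}) and Lemma \ref{lem:I}$(b)$, which applies because $Z$ and $Z_a$ are bounded in $H^3$. All the estimates below hold in $C^1$ with respect to $(\xi,\theta)$.

Put $E(|\xi|)=2\int_{\R^d}U^3(X)U(X-\xi)\,dX$. Its behaviour at infinity, and that of $E'$, follow from those of $U$ and $U'$ by dominated convergence. By the equation for $U$, a pair $i<j$ contributes $E\cos(\theta_i-\theta_j)$ to $\frac12\|Z\|^2$. The monomials $U_i^3U_j$ and $U_iU_j^3$ contribute $-2E\cos(\theta_i-\theta_j)$ to $-\frac12\int|Z|^4$. Every other mixed monomial has the form $(U_iU_j)(U_kU_l)$ with $i\ne j$ and $k\ne l$. By (\ref{eq:UU}) these contribute $\tO(\e^2)$. So, up to a constant and to $\tO(\e^2)$, $I_0(Z)$ is the first sum in (\ref{eq:model}).

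Next, $I_{loc}$ is local and invariant under translations and changes of phase. Hence $I_{loc}(Z)$ is a constant plus $\tO(\e)$.

Finally, $|Z|^2=\sum U_j^2+\tO(\e)$ in $H^1$. Up to a constant and to $\tO(\e^2)$, the nonlocal term is therefore the second sum in (\ref{eq:model}), with
$$
V=-\frac{16}{11}\,\mu(D_X)(U^2*U^2).
$$
In the periodic case we have used Poisson's summation formula. Away from the origin, the kernel of $\mu(D_X)$ is $-1/(\pi X^2)$ if $d=1$. If $d=2$ it is a positive multiple of
$$
-\partial^2_{X_1}(X_1^2+2X_2^2)^{-1/2}=-2V_0(X).
$$
Since $U^2*U^2$ is a Schwartz function with positive integral, the expansion of $\n V$ follows.
\end{pf}

\section{Balanced configurations}\label{sec:bal}

On the scale $L$, the exponential terms of (\ref{eq:model}) act as rigid bars of length one. A bar can pull if its ends are in phase, and push if they are in opposition. This suggests the following definition.

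For $Y=(Y_1,\dots,Y_n)\in(\R^d)^n$ put $\cV(Y)=\sum_{i<j}V_0(Y_i-Y_j)$. A pair $e=\{i,j\}$ with $|Y_i-Y_j|=1$ is called an {\it edge}. We say that $Y$ is {\it balanced} if:
\begin{description}
\item[$(B1)$] $|Y_i-Y_j|\ge1$ for $i\ne j$, and the edges form a connected graph on $\{1,\dots,n\}$;
\item[$(B2)$] near $Y$, the lengths $r_e$ of the edges and further variables $q\in\R^l$, $l\ge0$, are coordinates on the configurations modulo translations, and $q\mapsto\cV(1,q)$ has a nondegenerate local maximum at the point $q=0$ representing $Y$;
\item[$(B3)$] there are signs $\sigma_j=\pm1$ such that $\tau_e:=-\partial_{r_e}\cV(1,0)$ satisfies $\sigma_i\sigma_j\tau_e>0$ for every edge $e=\{i,j\}$.
\end{description}

For $d=1$ the chain $Y_j=j$ is balanced. Indeed $l=0$, and all the $\tau_e$ are positive because $V_0$ decreases on $\R_+$.

\begin{Lemma}\label{lem:four}
For $d=2$ there is a balanced configuration of four points which is invariant under no isometry of $\R^2$ other than the identity.
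\end{Lemma}
\begin{pf}
Write ${\bf e}(t)=(\cos t,\sin t)$, and consider an equilateral triangle with a tail:
$$
Y_1=-{\bf e}(\beta),\quad Y_2=0,\quad Y_3={\bf e}(\alpha),\quad Y_4={\bf e}(\alpha+\tfrac\pi3),\qquad|\alpha|,|\beta|\le0.03 .
$$
One has $|Y_1-Y_3|>1.9$ and $1.7<|Y_1-Y_4|<1.8$. So the edges are $12,23,24,34$, and $(B1)$ holds. An isometry preserving this set must fix each point, hence it is the identity. The four edge lengths and the angles $\alpha,\beta$ are local coordinates modulo translations. We have to choose $\alpha$ and $\beta$.

\medskip\noindent{\sl Step 1.} Put $v(t)=V_0({\bf e}(t))$ and $s=\sin^2t$. Then
$$
v=\frac{1-2s}{(1+s)^{5/2}},\qquad v'=\frac{(3s-\frac92)\sin2t}{(1+s)^{7/2}},\qquad v''=\frac{18s^3-93s^2+90s-9}{(1+s)^{9/2}},
$$
and
\begin{equation}\label{eq:gradV}
\n V_0(R{\bf e}(t))=\frac{-3v\,{\bf e}(t)+v'\,{\bf e}(t+\frac\pi2)}{R^4},\qquad
\partial_1V_0(R{\bf e}(t))=\frac{3(4s-1)\cos t}{R^4(1+s)^{7/2}} .
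\end{equation}
For $|t-t_0|\le0.03$ the following bounds hold.
$$
\begin{array}{c|c|c|c|c}
t_0&s&v&v'&v''\\ \hline
0&[0,\,0.0009]&[0.99,\,1]&[-0.27,\,0.27]&[-9,\,-8.8]\\
\pi/6&[0.224,\,0.277]&[0.24,\,0.34]&[-1.58,\,-1.39]&[2.2,\,3.7]\\
\pi/3&[0.723,\,0.776]&[-0.14,\,-0.11]&[-0.32,\,-0.24]&[0.99,\,1.24]
\end{array}
$$
To check them, only values at the end points are needed. Indeed, on each range of $s$ the numerator and the denominator of $v''$ are monotone. It then follows that $v'$ is monotone in $t$, while $v$ is monotone in $s$.

\medskip\noindent{\sl Step 2.} On our family, $\cV$ equals
$$
W(\alpha,\beta)=v(\alpha)+v(\beta)+v(\tfrac\pi3+\alpha)+v(\tfrac\pi3-\alpha)+F(\alpha,\beta)+F(\alpha+\tfrac\pi3,\beta),
$$
where
$$
F(\alpha,\beta)=v\Big(\frac{\alpha+\beta}2\Big)\,a\Big(\frac{\alpha-\beta}2\Big),\qquad a(t)=(2\cos t)^{-3}.
$$
We have $a'=3a\tan t$ and $a''=(3+12\tan^2t)a$. Thus $(a,|a'|,a'')$ is bounded by $(0.126,\,0.012,\,0.38)$ for $|t|\le0.03$, and by $(0.204,\,0.38,\,1.55)$ for $|t-\frac\pi6|\le0.03$. The eigenvalues of $D^2F$ are one half of those of
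$$
\begin{pmatrix}v''a&v'a'\\ v'a'&va''\end{pmatrix}.
$$
By the table, the latter are at most $0.4$ for the first $F$ term and at most $1.4$ for the second. Therefore, on the whole square,
\begin{equation}\label{eq:conc}
D^2W\le-{\rm diag}(5.4,\ 7.9).
\end{equation}
From $v'(\frac\pi6)=-3\sqrt3\,v(\frac\pi6)$ one finds $\n W(0,0)=-\frac13v(\frac\pi6)\,(1,2)$, and $\frac13v(\frac\pi6)<0.096$. Let $(\alpha,\beta)$ maximize $W$ on the square. Then
$$
0\le(\alpha,\beta)\cdot\n W(\alpha,\beta)\le0.096|\alpha|+0.192|\beta|-5.4\alpha^2-7.9\beta^2,
$$
which forces $|\alpha|,|\beta|<0.027$. So the maximum is interior, and $(B2)$ follows from (\ref{eq:conc}).

\medskip\noindent{\sl Step 3.} At this configuration $d\cV=-\sum\tau_e\,dr_e$. Put
$$
{\bf n}_+={\bf e}(\alpha+\tfrac{5\pi}6),\qquad {\bf n}_-={\bf e}(\alpha+\tfrac\pi6),\qquad {\bf b}=\n V_0(Y_4-Y_1).
$$
Moving $Y_4$ in the directions ${\bf n}_\pm$ and using (\ref{eq:gradV}), we get
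$$
-\tfrac{\sqrt3}2\,\tau_{34}=k(\alpha)+{\bf b}\cdot{\bf n}_+,\qquad -\tfrac{\sqrt3}2\,\tau_{24}=k(-\alpha)+{\bf b}\cdot{\bf n}_-,
$$
where
$$
k(t)=v'(\tfrac\pi3+t)-\tfrac{3\sqrt3}2\,v(\tfrac\pi3-t)-\tfrac12v'(\tfrac\pi3-t).
$$
One computes $k(0)>0.183$, and the table gives $|k'|\le1.24$. Hence $k(\pm\alpha)>0.149$. On the other hand, $Y_4-Y_1=R{\bf e}(t)$ with $|t-\frac\pi6|\le0.03$ and $R^4\ge8.36$. By (\ref{eq:gradV}), $|{\bf b}|\le0.225$ and $|{\bf b}_1|\le0.02$. So
$$
|{\bf b}\cdot{\bf n}_\pm|\le0.02+0.527\cdot0.225<0.14,
$$
and $\tau_{24},\tau_{34}<0$.

The table also gives $|\n V_0(Y_3-Y_1)|\le0.19$ and $|\n V_0(Y_3-Y_4)|\le0.53$. Moving $Y_1$ in the direction ${\bf e}(\beta)$, and then $Y_3$ in the direction ${\bf n}_-$, we obtain
$$
\tau_{12}\ge3v(\beta)-0.19-0.225>0,\qquad
\tfrac{\sqrt3}2\,\tau_{23}\ge\tfrac{3\sqrt3}2\,v(\alpha)-0.14-0.19-0.53>0 .
$$
Thus $(B3)$ holds with $\sigma=(1,1,1,-1)$.
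\end{pf}

\section{Main results}\label{sec:main}

We first recall the topological tool. We denote by $\T^N$ the $N$-dimensional torus.

\begin{Theorem}[\cite{CZ}, see also \cite{Ch}]\label{th:CZ}
Let $f(\vartheta,z)$ be a smooth function on $\T^N\times\R^l$. Suppose that $f$ is the sum of a nondegenerate quadratic form in $z$ and of a bounded function with bounded gradient. Then $f$ has at least $N+1$ critical points.
\end{Theorem}

We use it in the following local form.

\begin{Lemma}\label{lem:block}
Let $B_1,\dots,B_k$ be closed Euclidean balls centred at $0$, and let $\Phi(\vartheta,z_1,\dots,z_k)$ be smooth on $\T^N\times B_1\times\dots\times B_k$. Suppose that there are signs $\nu_i$ such that $\nu_i\,z_i\cdot\n_{z_i}\Phi>0$ whenever $z_i\in\partial B_i$. Then $\Phi$ has at least $N+1$ interior critical points.
\end{Lemma}
\begin{pf}
We may assume that the radii are $1$. By compactness the inequalities hold for $t_0\le|z_i|\le1$, for some $t_0<1$. Take a smooth nondecreasing $\varrho:[0,\infty)\to[0,1]$ with $\varrho(t)=t$ for $t\le t_0$, constant for large $t$. Take a smooth $\chi$ with $\chi=0$ on $[0,t_0]$, $\chi'>0$ on $(t_0,\infty)$, and $\chi(t)=t^2$ for large $t$. Theorem \ref{th:CZ} applies to
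$$
f=\Phi\Big(\vartheta,\varrho(|z_1|)\frac{z_1}{|z_1|},\dots,\varrho(|z_k|)\frac{z_k}{|z_k|}\Big)+\sum_i\nu_i\chi(|z_i|).
$$
If $|z_i|>t_0$ then $\nu_iz_i\cdot\n_{z_i}f>0$. So the critical points of $f$ lie where all $|z_i|\le t_0$, and there $\n f=\n\Phi$.
\end{pf}

Our first result concerns solitary waves.

\begin{Theorem}\label{th:sol}
Let $d\in\{1,2\}$ and let $Y$ be a balanced configuration. For every sufficiently small $\e>0$, {\rm(WW)} has a solitary wave of speed $\sqrt{2-\e^2}$ and of the form {\rm(\ref{eq:shape})}, with $\xi_j=L(Y_j+o(1))$.
\end{Theorem}
\begin{pf}
We may assume $Y_1=0$. Let $Y(r,q)$ be the configuration with coordinates $(r,q)$ and first point at $0$. Put $\lambda=b_0\e L^{-d-2}$, and let $r_e^*$ be the large solution of $E(r_e^*)=\lambda|\tau_e|$. By Lemma \ref{lem:Phi},
$$
r_e^*=L+\tfrac{d+5}2\log L+O(1).
$$
On $\{\xi_1=0\}$ we introduce variables $(\vartheta,s,\varphi,q)$ by
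$$
\xi=L\,Y\Big(\frac{r^*+s}L,\,q\Big),\qquad e^{i\theta_j}=\sigma_je^{i(\vartheta+\varphi_j)},\qquad\varphi_1=0 .
$$
They range over the set
$$
\vartheta\in\T^1,\qquad|s_e|\le1,\qquad|\varphi|\le\rho_1,\qquad|q|\le\rho_1,
$$
where $\rho_1>0$ is small and independent of $\e$. Condition (\ref{eq:sep}) holds there. A pair which is not an edge is at distance at least $(1+c_1)L$, with $c_1>0$. Its exponential term in (\ref{eq:model}) is therefore $O(\e^{1+c_1})$, which is negligible. Lemma \ref{lem:Phi} now gives, uniformly, with $e=\{i,j\}$,
\begin{align}
\lambda^{-1}\partial_{s_e}\Phi_\e&=\tau_ee^{-s_e}\cos(\varphi_i-\varphi_j)+\partial_{r_e}\cV(1,q)+o(1),\label{eq:ds}\\
\lambda^{-1}\varphi\cdot\n_\varphi\Phi_\e&=\sum_e|\tau_e|e^{-s_e}(\varphi_i-\varphi_j)\sin(\varphi_i-\varphi_j)+o(1),\label{eq:dphi}\\
(L\lambda)^{-1}\n_q\Phi_\e&=\n_q\cV(1,q)+o(1).\label{eq:dq}
\end{align}
Fix $\rho_1$ small, and then take $\e$ small. Since $\partial_{r_e}\cV(1,0)=-\tau_e$, (\ref{eq:ds}) shows that $s_e\partial_{s_e}\Phi_\e$ has the sign of $-\tau_e$ at $s_e=\pm1$. The right hand side of (\ref{eq:dphi}) is positive for $|\varphi|=\rho_1$, because the graph is connected and $\varphi_1=0$. By $(B2)$ and (\ref{eq:dq}), $q\cdot\n_q\Phi_\e<0$ for $|q|=\rho_1$.

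Lemma \ref{lem:block} provides a critical point. By Remark \ref{rem:tr} and Lemma \ref{lem:w} it gives a solution of the form (\ref{eq:shape}). This solution tends to $0$ at infinity, since $\hat\eta\in L^1$.
\end{pf}

Applying the theorem to the chain $Y_j=j$, we find:

\begin{Corollary}\label{cor:chain}
Let $d=1$ and $n\ge1$. For $\e$ small, {\rm(WW)} has a solitary wave made of $n$ packets, consecutive packets being at distance $(1+o(1))\,\e^{-1}\log(1/\e)$.
\end{Corollary}

To detect asymmetry we use a consequence of (\ref{eq:shape}).
\begin{description}
\item[$(*)$] In the variable $X$, the set $\{|\eta|\ge\e\gamma U(0)\}$ is at bounded Hausdorff distance from the set of centres $\{\xi_j\}$.
\end{description}
Every symmetry of $\eta$ preserves the first of these sets.

\begin{Theorem}\label{th:3d}
Let $d=2$. For every $c<\sqrt2$ sufficiently close to $\sqrt2$, {\rm(WW)} has a solitary wave whose profile $\eta$ is invariant under no isometry of $\R^2$ other than the identity.
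\end{Theorem}
\begin{pf}
Apply Theorem \ref{th:sol} to the configuration of Lemma \ref{lem:four}. Let $\e\to0$ along a sequence, and let $x\mapsto R_\e x+t_\e$ be isometries preserving $\eta$. We claim that $R_\e\to I$. We may assume that $R_\e\to R\in O(2)$.

The function $|\hat\eta|$ is invariant under $R_\e$. Moreover $\|\eta_1\|_{L^2}$ is bounded below, $\|h(\eta_1)\|_{L^2}=\tO(\e)$, and the envelope is bounded in $H^1$. So the measure $|\hat\eta|^2dk$ concentrates at $\pm e_1$. Hence $Re_1=\pm e_1$, that is, $R$ is diagonal. In particular $R$ commutes with the change of variables $x\mapsto X$. Dividing $X$ by $L$ and using $(*)$, we find an isometry with linear part $R$ which preserves $\{Y_1,\dots,Y_4\}$. By Lemma \ref{lem:four}, $R=I$. This proves the claim.

For $\e$ small, the linear parts of the symmetries of $\eta$ thus form a subgroup of $O(2)$ contained in a small neighbourhood of $I$. Such a subgroup is trivial. Finally, a solitary wave is invariant under no nonzero translation.
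\end{pf}

We turn to periodic waves. For $d=1$ the long range force is repulsive. On a circle it can therefore keep apart several chains of different lengths.

\begin{Theorem}\label{th:per}
Let $d=1$, and let $(n_1,\dots,n_N)$ be any sequence of positive integers. There is $\e_0>0$ such that, whenever
$$
0<\e<\e_0,\qquad \e^{-1}L^2\le\Lambda\le\e^{-5/4},
$$
{\rm(WW)} has a $\Lambda$-periodic solution of speed $\sqrt{2-\e^2}$ and of the form {\rm(\ref{eq:shape})}, with the following structure. In each period the centres $\xi_j$ form $N$ consecutive groups, with $n_1,\dots,n_N$ elements. Consecutive centres are at distance $L(1+o(1))$ within a group, and at distance at least $C^{-1}L^2$ between groups.

If the sequence is fixed by no nontrivial cyclic shift, there are at least $N+1$ such solutions, none of which is a translate of another.
\end{Theorem}
\begin{pf}
We have $L^2\le P\le\e^{-1/4}$. On the simplex $0=t_1<t_2<\dots<t_N<1$ consider
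$$
{\cal W}(t)=\sum_{\alpha<\beta}n_\alpha n_\beta\sum_{l\in\Z}\frac1{(t_\beta-t_\alpha+l)^2}.
$$
This function has a positive definite Hessian and tends to $+\infty$ at the boundary. Let $t^*$ be its minimum point.

Put the first centre of the group $\alpha$ at $Pt_\alpha$, with $|t-t^*|\le\rho_1$, and give it a free phase $\vartheta_\alpha\in\T^1$. Inside the group, use the variables $s_e,\varphi_j$ of the proof of Theorem \ref{th:sol} for the chain of $n_\alpha$ points.

Between different groups, periodic copies included, the exponential terms of (\ref{eq:model}) are $O(e^{-P/C})$, which is smaller than any power of $\e$. The derivatives of the algebraic terms with respect to $\xi$ add up to $O(\e P^{-3})=o(\lambda)$. Hence (\ref{eq:ds}) and (\ref{eq:dphi}) remain valid, with no variable $q$.

The terms internal to a group do not depend on $t$, and each group has diameter $O(L)=o(P)$. So Lemma \ref{lem:Phi} gives
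$$
\n_t\Phi_\e=b_0\e P^{-2}\big(\n{\cal W}(t)+o(1)\big)+P\,\tO(\e^2)=b_0\e P^{-2}\big(\n{\cal W}(t)+o(1)\big),
$$
because $\e P^3\le\e^{1/4}$. Therefore $(t-t^*)\cdot\n_t\Phi_\e>0$ for $|t-t^*|=\rho_1$. Lemma \ref{lem:block}, with $\vartheta\in\T^N$, yields $N+1$ critical points. They give solutions by Remark \ref{rem:tr} and Lemma \ref{lem:w}.

Suppose now that the sequence has no cyclic symmetry, and that two of these solutions are translates of each other. Translate the parameters of the first as in Remark \ref{rem:tr}. We get two decompositions $A=Z+w=Z'+w'$ of the same envelope, with $w\perp T_Z$ and $w'\perp T_{Z'}$. Since $\|Z-Z'\|=\tO(\e)$, the two sets of parameters agree up to $o(1)$ after a shift of the labels. This shift preserves the sizes of the groups, so it is a whole number of periods, and we may take it to be zero. The map
$$
(\xi,\theta)\mapsto\big((A-Z|Z_a)\big)_a
$$
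vanishes at both sets of parameters. In a fixed small ball around them its Jacobian is close to minus the Gram matrix, so the map is injective there. Hence the parameters coincide. As $\xi_1=0$ at both critical points, the translation is trivial and the two critical points are the same.
\end{pf}

\begin{Corollary}\label{cor:per}
Let $d=1$ and $K\ge1$. For every sufficiently large $\Lambda$, {\rm(WW)} has at least $K$ solutions of minimal period $\Lambda$ and of the same speed, distinct modulo translations and reflections, such that
$$
\eta(2x_0-\cdot)\not\equiv\eta\qquad\forall\,x_0\in\R .
$$
Their $C^2$ norms tend to $0$ as $\Lambda\to\infty$.
\end{Corollary}
\begin{pf}
Take $\e=\Lambda^{-4/5}$ and apply Theorem \ref{th:per} to the sequences $(1,2,j)$, $3\le j\le K+2$. By $(*)$, the cyclic sequence of the sizes of the groups can be read from $\eta$. A reflection reverses this sequence, and $(j,2,1)$ is not a cyclic shift of $(1,2,j)$. So $\eta$ has no axis of symmetry. A smaller period would make $(1,2,j)$ invariant under a nontrivial cyclic shift, which is not the case. Different values of $j$ give waves which are not congruent. The last assertion follows from (\ref{eq:L1}) and Lemma \ref{lem:h}.
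\end{pf}

\begin{Remark}
The periods of these waves tend to infinity as their amplitudes tend to zero. For this reason they are not seen by a local bifurcation analysis at a fixed period, such as that of \cite{Se}.
\end{Remark}

\begin{Remark}
Two related questions are not settled here. The first is the existence of the asymmetric {\it two-dimensional solitary} waves computed in \cite{WVM}: on the line the only balanced configurations are the chains, which are symmetric. The second is the case of zero surface tension \cite{Zu}, in which the linear speed has no positive minimum and our packets are not available.
\end{Remark}

\end{document}
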